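# The rank conjecture for products of spheres at large primes, and the discrete degree of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $(\mathbb Z/p)^r$ acts freely on a product of $k$ spheres, and $p$ exceeds an explicit constant depending only on $k$, then $r$ is at most the number of odd-dimensional factors. The dimensions and the action on homology are arbitrary. We also prove the rank conjecture for three spheres at every odd prime. Finally, we answer a question of Mundet i Riera: a compact connected $n$-manifold has discrete degree of symmetry at most $n$.

## 1. Introduction

### Products of spheres

The rank conjecture states that if $(\mathbb Z/p)^r$ acts freely on $X=S^{n_1}\times\dots\times S^{n_k}$, then $r\le k$. VandeBogert [V] recently proved it for $p=2$. For odd $p$, the main known cases are:

- $k\le 2$ (Smith; Heller [He]);
- all $n_i$ equal (Carlsson [C]; Adem–Browder [AB]);
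- all $n_i$ large compared with their differences (Okutan–Yalçın [OY]);
- $p>3\dim X$ (Hanke [Ha]).

VandeBogert and Walker have announced the inequality $(\dim H^*(X;\mathbb F_p))^{p-1}\ge p^r$ for free actions on finite complexes [V, §1]. For products of spheres it gives $r\le k(p-1)/\log_2p$.

For a fixed prime, Hanke's theorem covers only finitely many products of spheres. We remove the dependence on the dimensions.

**Theorem A.** *Let $p$ be an odd prime and $G=(\mathbb Z/p)^r$. Let $X$ be a finite-dimensional $G$-CW complex with the mod $p$ cohomology ring of $S^{n_1}\times\dots\times S^{n_k}$, where all $n_i\geq 1$. Let $k_o$ be the number of odd $n_i$. Suppose that either*

*(a) $p\ge 2k(k+3)^{k/2}+2$, or*

*(b) all $n_i$ are odd and $p>2^{k-1}$.*

*Then some point of $X$ has a stabilizer of rank at least $r-k_o$. In particular, if the action is free, then $r\le k_o$.*

Linear actions show that the conclusion is sharp.

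**Theorem B.** *Let $p$ be odd. If $(\mathbb Z/p)^4$ acts freely and cellularly on a nonempty finite-dimensional complex $X$, then $\dim H^*(X;\mathbb F_p)\ge10$.*

Together with the known case $p=2$, this settles the rank conjecture for three spheres. The new cases are $p\ge5$. The case $p=3$ follows from the VandeBogert–Walker inequality, for which we include a proof.

Both theorems apply to free continuous actions on compact manifolds, since the quotient has the homotopy type of a finite complex. We do not settle the rank conjecture for $k\ge4$ at odd primes below the bounds of Theorem A.

### The discrete degree of symmetry

For a compact topological manifold $M$, let $\operatorname{disc-sym}(M)$ be the largest $r$ such that $(\mathbb Z/m)^r$ acts effectively and continuously on $M$ for arbitrarily large $m$. Mundet i Riera asked whether $\operatorname{disc-sym}(M)\le n$ for every compact connected $n$-manifold [M2, Question 3.4].

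For closed connected manifolds he proved the bound $\lfloor 3n/2\rfloor$ [M1]. He also proved the bound $n$ in special cases, including $n\le3$, nonzero Euler characteristic, and manifolds with a map of nonzero degree to $T^n$ (see [M2, §4]).

**Theorem C.** *Every compact connected topological $n$-manifold $M$ satisfies $\operatorname{disc-sym}(M)\le n$. More precisely, let $M$ be closed and put $b=\max_p\dim H^*(M;\mathbb F_p)$. If $q\ge b^2$ is a prime power and $(\mathbb Z/q)^r$ acts effectively on $M$, then $r\le n$.*

By [M2, §3], the first assertion has an equivalent form: every finite abelian group acting effectively on $M$ has a subgroup generated by $n$ elements whose index is bounded in terms of $M$.

### Method

Our method resembles an idea of Amann and Zoller [AZ]. An inequality from commutative algebra constrains a group action once the higher operations vanish on the relevant part of the equivariant cochains. Formality of the whole orbit space is not needed. They apply this to rational torus actions, both for algebras (formal cores) and for modules (Hirsch–Brown models).

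In characteristic $p$, the operations in the way are Steenrod powers and $p$-fold Massey products. Hanke avoids them for degree reasons and then adapts Halperin's commutative algebra argument [Hp]. We use instead that these operations need $p$ inputs, whatever their degrees.

Sections 2–5 carry this out for algebras, using a weight filtration whose length depends only on $k$. Sections 6–8 carry it out for modules and are independent of Sections 2–5.

**Notation.** Put $\mathbb F=\mathbb F_p$. All cohomology has coefficients in $\mathbb F$. Except in Section 8, $p$ is odd and $G=(\mathbb Z/p)^r$, so that
$$R=H^*(BG)=\mathbb F[t_1,\dots,t_r]\otimes\Lambda(s_1,\dots,s_r),\qquad |t_i|=2,\quad |s_i|=1.$$

## 2. Filtered algebras and cells

We work in the symmetric monoidal $\infty$-category $\operatorname{Fun}(BG,D(\mathbb F))$ of complexes with $G$-action; see [L] for the foundations. For an object $Q$, write $H^*(Q)$ for its underlying cohomology and $H^*_G(Q)$ for its hypercohomology. We often use the following fact:
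$$H^q(Q)=0\text{ for all }q<n\quad\Longrightarrow\quad H^n_G(Q)=H^n(Q)^G.\tag{1}$$

A *filtered object* is a sequence $B_0\to B_1\to\cdots$, with $B_m=0$ for $m<0$. We call $m$ the *weight*, and put
$$B(\omega)_m=B_{m-\omega},\qquad \operatorname{gr}_mB=\operatorname{cofib}(B_{m-1}\to B_m).$$
Unfiltered objects are regarded as constant sequences.

An *algebra* means an $E_\infty$-algebra in filtered objects, for the Day convolution. Thus products add weights. Both $\operatorname{gr}$ and the functor forgetting $G$ are symmetric monoidal and preserve colimits.

Let $B$ be an algebra, let $\omega\ge1$, and let $e\in H^{n+1}_G(B_\omega)$. *Attaching a cell* of degree $n$ and weight $\omega$ along $e$ means forming the pushout
$$B\langle v\rangle=B\otimes_{\operatorname{Sym}(\mathbb F(\omega)[-n-1])}\mathbb F,$$
where $\operatorname{Sym}$ is the free $E_\infty$-algebra functor. We need three standard properties.

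**(C1)** An algebra map $\varphi:B\to B'$ extends to $B\langle v\rangle$ if and only if $\varphi(e)=0$. Extensions correspond to nullhomotopies, so an extension can be altered by any class in $H^n_G(B'_\omega)$.

**(C2)** A nullhomotopy of $e$ identifies $B\langle v\rangle$ with $B\otimes\operatorname{Sym}(\mathbb F(\omega)[-n])$. In general, $B\langle v\rangle$ has an exhaustive increasing filtration with quotients $B(j\omega)\otimes\operatorname{Sym}^j(\mathbb F[-n])$, for $j\ge0$. Its first attaching map is multiplication by $e$. This filtration comes from giving $B$ auxiliary filtration $0$ and the cell auxiliary filtration $1$.

**(C3)** In weights below $p$, only the terms with $j<p$ contribute. For these, $j!$ is invertible. So in these weights $\operatorname{Sym}(\mathbb F(\omega)[-n])$ has the cohomology of a polynomial algebra on $v$ if $n$ is even, and of an exterior algebra if $n$ is odd. In particular, for $n$ odd and $m<p$,
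$$B\langle v\rangle_m\simeq\operatorname{cofib}\big(e:B_{m-\omega}[-n-1]\to B_m\big).\tag{2}$$

## 3. A test algebra

We would like to set the classes $s_i$ equal to zero. This cannot be done without also killing $t_i$, which is a $p$-fold Massey power of $s_i$. It can, however, be done in bounded weight.

Let $D$ be a finitely generated commutative graded algebra over $\mathbb F[\tau]=\mathbb F[\tau_1,\dots,\tau_r]$, where $|\tau_i|=2$. Assume that $D$ is concentrated in even nonnegative degrees. Give it the zero differential and the trivial action, so that $H^*_G(D)=R\otimes D$. Define
$$K(D)=D\langle\sigma_1,\dots,\sigma_r,\eta_1,\dots,\eta_r\rangle.$$
All these cells have weight $1$. The cell $\sigma_i$ is attached along $s_i$, and $\eta_i$ along $t_i-\tau_i$.

We make this construction once for $\mathbb F[\tau]$ and then extend scalars, so that $K(D)$ is functorial in $D$. After forgetting $G$, all the attaching classes vanish modulo $(\tau)$. Hence there is a nonequivariant algebra map
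$$\rho:K(D)\to D/(\tau)$$
extending the quotient map and natural in $D$.

Put $L_m=H^*_G(K(D)_m)$.

**Lemma 1.** *For $1\le m\le p-2$, the map $D\to L_m$ is injective, and its image equals the image of $L_{m-1}\to L_m$. Moreover, $t_i=\tau_i$ in $L_m$.*

*Proof.* Put $E_m=H^*_G(\operatorname{gr}_mK(D))$. There are long exact sequences
$$\cdots\to L_{m-1}\to L_m\to E_m\xrightarrow{\ \partial\ }L_{m-1}\to\cdots.$$
The composites $d:E_m\to L_{m-1}\to E_{m-1}$ form the first differential of the multiplicative spectral sequence of $K(D)$.

The attaching maps vanish after applying $\operatorname{gr}$. Thus, in weights below $p$, the complex $(E,d)$ is, up to signs,
$$R\otimes D\otimes\mathbb F[\sigma]\otimes\Lambda(\eta),\qquad d\sigma_i=s_i,\quad d\eta_i=t_i-\tau_i.$$
This is the tensor product of the Koszul complex of the regular sequence $(t_i-\tau_i)$ in $D[t]$ with the complexes $\mathbb F[\sigma_i]\otimes\Lambda(s_i)$. Since $d\sigma_i^j=j\sigma_i^{j-1}s_i$, the latter have no homology in weights at most $p-2$ other than $\mathbb F\cdot1$.

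Therefore $(E,d)$ is exact at $E_m$ for $1\le m\le p-2$, and $E_0/dE_1=D$. In particular, the image of $L_0\to L_1$ is $D$, and $t_i=\tau_i$ there.

Now let $2\le m\le p-2$ and $y\in L_{m-1}$. The image of $y$ in $E_{m-1}$ is a cycle, so it equals $da$ for some $a\in E_m$. Then $y-\partial a$ comes from $L_{m-2}$ and has the same image in $L_m$ as $y$. By induction, the image of $L_{m-1}\to L_m$ is the image of $D$.

Finally, suppose that $y\in L_{m-1}$ comes from $D$ and vanishes in $L_m$. Then $y=\partial a$ for some $a\in E_m$. We have $da=0$, because $y$ comes from $L_{m-2}$. By exactness, $a$ lies in the image of $d$ and hence in the image of $L_m$. So $y=\partial a=0$. Injectivity follows by induction. ∎

## 4. A model of bounded weight

Assume hypothesis (a) of Theorem A. Let $A=C^*(X)$, regarded as a constant algebra, and let $H=H^*(X)$.

### Generators

The algebra $H$ has generators $y_1,\dots,y_k$ of degrees $n_1\le\dots\le n_k$ with $y_i^2=0$. The squarefree monomials form a basis.

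The group $G$ fixes every even generator. To see this, suppose that $n_i$ is even and that $u=\lambda y_i+u'$ is homogeneous with $u^2=0$, where $\lambda\ne0$ and $u'$ is a combination of the other monomials. For degree reasons, $u'$ does not involve $y_i$. The equation $2\lambda y_iu'+u'^2=0$ then forces $u'=0$. So $G$ permutes the lines spanned by the even generators. Since $p>k$, it fixes each line, and a $p$-group acts trivially on a line over $\mathbb F$.

The action on the indecomposables of each odd degree can be made unitriangular. After a linear change of the odd generators, we may therefore assume that
$$gy_i-y_i\text{ lies in the subalgebra generated by }y_1,\dots,y_{i-1}\quad\text{for all }g\in G.\tag{3}$$

### Weights

For $I\subseteq\{1,\dots,k\}$, write $n_I=\sum_{j\in I}n_j$, and define $\omega_I$ similarly.

**Lemma 2.** *There are integers $\omega_1,\dots,\omega_k\ge2$ with the following properties.*

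- **(W1)** *If $I\subseteq\{1,\dots,i-1\}$ and $n_I\le n_i$, then $\omega_I\le\omega_i-2$.*
- **(W2)** *If $n_i$ is even and $n_I<2n_i$, then $\omega_I<2\omega_i$.*
- **(W3)** *The numbers $W=\sum_i\omega_i$ and $2\omega_i$ are at most $p-2$.*

*Proof.* For $k=1$, take $\omega_1=2$. Let $k\geq2$.

Consider the real inequalities $\omega_i-\omega_I\ge1$ for the pairs $(i,I)$ in (W1), and $2\omega_i-\omega_I\ge1$ for the pairs in (W2). They are satisfied by $\omega_i=Nn_i+2^i$ for large $N$. Taking $I=\emptyset$ shows that the solution polyhedron lies in the positive orthant. So it has a vertex, which solves a nonsingular system $\Phi\omega=(1,\dots,1)^{T}$ of $k$ of these constraints.

Multiply this vertex by $2|\det\Phi|$. By Cramer's rule, the new coordinates are the integers $2|\det\Phi_i|$, where $\Phi_i$ is $\Phi$ with its $i$th column replaced by ones. They satisfy (W1) and (W2).

Every row of $\Phi_i$ has at most one entry equal to $2$, and its other entries lie in $\{0,\pm1\}$. Hadamard's inequality gives $\omega_i\le2(k+3)^{k/2}$, which implies (W3). ∎

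### The model

Starting from $T=\mathbb F$, we build an algebra $T$ with a map $T\to A$. We attach:

- for each $i$, a cell $y_i$ of degree $n_i$ and weight $\omega_i$;
- for each $i$ with $n_i$ even, a cell $w_i$ of degree $2n_i-1$ and weight $2\omega_i$.

Cells are attached in order of degree. Within one degree, the $y_i$ come first, in order of index.

At any stage, call a monomial in the attached $y_i$ *admissible* if $y_i$ occurs at most once whenever $n_i$ is odd or $w_i$ has been attached. We maintain the following property.

**(∗)** Each attached $y_i$ is a class in $H^{n_i}(T_{\omega_i})$ that maps to $y_i\in H$. For $m<p$, the admissible monomials of weight at most $m$ form a basis of $H^*(T_m)$.

It follows that the admissible monomials of weight exactly $m$ form a basis of $H^*(\operatorname{gr}_mT)$.

When a cell of degree $n$ is about to be attached, every $w_l$ with $2n_l\le n$ is already present. So every admissible monomial of degree at most $n$ is squarefree. In particular,
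$$H^q(T_m)\to H^q\text{ is injective for }q\le n\text{ and }m<p.\tag{4}$$

**Attaching $y_i$.** Put $n=n_i$ and $m=\omega_i-2$, and let $Q$ be the cofibre of $T_m\to A$. By (W1), in degrees at most $n$ the image of $H^*(T_m)$ is the subalgebra generated by $y_1,\dots,y_{i-1}$. Together with (4), this gives $H^q(Q)=0$ for $q<n$.

By (3), the image of $y_i$ in $H^n(Q)$ is invariant. By (1), it defines an equivariant class. The boundary of this class is an element
$$e\in H^{n+1}_G(T_{\omega_i-2}),$$
and it comes with a nullhomotopy of its image in $A$. Attach the cell along the image of $e$ in weight $\omega_i$, and use this nullhomotopy to extend the map to $A$.

Nonequivariantly, $e$ vanishes, because the class in $H^n(Q)$ lifts to $y_i\in H^n(A)$. By (C2), the new algebra is nonequivariantly free over $T$ on one generator. We can choose that generator to map to $y_i$. Now (C3) gives (∗).

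Call the new algebra $T'$. By (W1), $\operatorname{gr}_{\omega_i}T'$ has no cohomology below degree $n_i$, and its cohomology in degree $n_i$ is spanned by $y_i$. By (1), this class has a unique equivariant lift
$$\bar y_i\in H^{n_i}_G(\operatorname{gr}_{\omega_i}T').$$
We use the same name for its images at later stages.

**Attaching $w_i$.** Put $n=2n_i-1$ and $m=2\omega_i$, and let $Q$ be the cofibre of $T_m\to A$. By (W2) and (4), the map $H^q(T_m)\to H^q$ is bijective for $q\le n$. So $H^q(Q)=0$ for $q<n$, and
$$H^n(Q)=\ker\big(H^{n+1}(T_m)\to H^{n+1}\big).$$

The class $y_i\in H^{n_i}(T_{\omega_i})$ is invariant, by (4) and the invariance of its image in $H$. So $y_i^2$ is an invariant element of this kernel. As before, we obtain a class $e\in H^{2n_i}_G(T_{2\omega_i})$ that restricts to $y_i^2$, together with a nullhomotopy in $A$. Attach $w_i$ along $e$.

Before this attachment, multiplication by $y_i^2$ sends admissible monomials injectively to admissible monomials. So (2) gives (∗) for the new algebra.

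We record one more fact about this class $e$:
$$\text{the image of }e\text{ in }H^{2n_i}_G(\operatorname{gr}_{2\omega_i}T)\text{ is }\bar y_i^{\,2}.\tag{5}$$
Indeed, both classes restrict to $y_i^2$. By (W2), $\operatorname{gr}_{2\omega_i}T$ has no cohomology below degree $2n_i$, so (1) shows that they are equal.

Once all cells have been attached, (∗) shows that
$$T_W\to A\text{ is an equivalence.}\tag{6}$$

## 5. Proof of Theorem A

Let $\mathfrak a$ be the kernel of $\mathbb F[t]\to H^*_G(X)$. It suffices to prove the following bound on Krull dimension:
$$\dim\mathbb F[t]/\mathfrak a\ge r-k_o.\tag{7}$$

Indeed, for each stabilizer $E$, let $\mathfrak p_E$ be the kernel of $\mathbb F[t]\to H^*(BE)$. The quotient by $\mathfrak p_E$ has dimension $\operatorname{rank}E$. The product of these ideals restricts to zero on every orbit. By induction over the skeleta, a power of that product lies in $\mathfrak a$. So (7) forces some stabilizer to have rank at least $r-k_o$.

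### Case (a)

We construct a graded ring $D$ and an algebra map $\varphi:T\to K(D)$, one cell at a time. Start with $T=\mathbb F$ and $D=\mathbb F[\tau]$. At each step, let $e$ be the class constructed in Section 4 for the next cell. By (W3), Lemma 1 applies in all the weights used below.

*The cell $y_i$, with $n_i$ odd.* The class $e$ has weight $\omega_i-2$. By Lemma 1, the image of $\varphi(e)$ in weight $\omega_i-1$ is an element $P_i\in D$ of degree $n_i+1$. Replace $D$ by $D/(P_i)$, and extend $\varphi$ by (C1).

*The cell $y_i$, with $n_i$ even.* The image of $\varphi(e)$ in weight $\omega_i-1$ is an element of $D$ of odd degree, so it is zero.

Let $T^\flat$ be obtained from $T$ by attaching the cell in weight $\omega_i-1$ instead of $\omega_i$. There is a canonical map $T'\to T^\flat$, and $\varphi$ extends to $T^\flat$. Adjoin to $D$ a polynomial variable $Z_i$ of degree $n_i$, and alter the extension by $Z_i$ as in (C1). The new $\varphi$ is the composite
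$$T'\to T^\flat\to K(D[Z_i]).$$

By (W1), $\operatorname{gr}_{\omega_i}T^\flat$ has no cohomology in degrees at most $n_i$. So (1) gives
$$\varphi(\bar y_i)=0.\tag{8}$$
Since the unaltered extension was defined over $D$, we also have
$$\rho\varphi(y_i)=\pm Z_i+d_i,\tag{9}$$
where $d_i$ is a homogeneous polynomial of degree $n_i$ in the earlier variables $Z_j$.

*The cell $w_i$.* By (5) and (8), the image of $\varphi(e)$ in $H^*_G(\operatorname{gr}_{2\omega_i}K(D))$ is zero. So $\varphi(e)$ comes from weight $2\omega_i-1$. By Lemma 1, it is an element $P_i\in D$ of degree $2n_i$. Replace $D$ by $D/(P_i)$ and extend $\varphi$.

At the end, $D$ is the quotient of a polynomial ring in $r+k-k_o$ variables by $k$ homogeneous elements of positive degree. Krull's height theorem gives
$$\dim D\ge r-k_o.$$

For $n_i$ even, we have $y_i^2=0$ in $H^*(T_{2\omega_i})$. By (9), $(\pm Z_i+d_i)^2=0$ in $D/(\tau)$. By induction on $i$, every $Z_i$ is nilpotent in $D/(\tau)$. Hence $D$ is a finite $\mathbb F[\tau]$-module.

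Now let $f(t)\in\mathfrak a$. By (6), $f(t)\cdot1=0$ in $H^*_G(T_W)$. Applying $\varphi$ and Lemma 1 gives $f(\tau)=0$ in $D$. So $D$ is a finite module over $\mathbb F[t]/\mathfrak a$, with $t_i$ acting as $\tau_i$. This proves (7).

### Case (b)

Here the test algebra is not needed. Choose generators satisfying (3). Put $W_0=0$, $W_i=2^{i-1}$ for $i\geq1$, and $\omega_i=W_i-W_{i-1}$.

Every squarefree monomial in $y_1,\dots,y_{i-1}$ has weight at most $W_{i-1}\le\omega_i$. So we can attach the cells $y_i$ as in Section 4, using $m=\omega_i$ in place of $\omega_i-2$, and (∗) still holds.

Let $T^{(i)}$ be the $i$th stage. By (∗), the structure maps identify all the objects $T^{(i)}_m$ with $W_i\le m<p$. Call this common object $B^{(i)}$. Then $B^{(0)}=\mathbb F$ and $B^{(k)}\simeq A$. Formula (2), in weight $W_i$, gives cofibre sequences
$$B^{(i-1)}[-n_i-1]\to B^{(i-1)}\to B^{(i)}.$$

Let $\Pi_i(\lambda)$ be the Hilbert series of the finitely generated $\mathbb F[t]$-module $H^*_G(B^{(i)})$. For $0<\lambda<1$, the long exact sequence gives
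$$\Pi_i(\lambda)\ge(1-\lambda^{n_i+1})\,\Pi_{i-1}(\lambda).$$
Since $\Pi_0(\lambda)=(1-\lambda)^{-r}$, the pole of $\Pi_k$ at $\lambda=1$ has order at least $r-k$. The module $H^*_G(X)$ has annihilator $\mathfrak a$, so (7) follows. ∎

## 6. A Hirsch–Brown model at odd primes

A complex of $\mathbb FG$-modules is *perfect* if it is quasi-isomorphic to a bounded complex of finitely generated free modules. A complex $C$ is perfect whenever $H^*(C)$ is finite-dimensional and $H^*_G(C)$ is bounded. This is because its minimal injective resolution consists of free modules of ranks $\dim H^q_G(C)$.

The next proposition turns a small perfect complex into a differential module of the same size over a polynomial ring. It uses the shifted cyclic subgroups of Dade and Carlson.

**Proposition 3.** *Let $C$ be a perfect complex of $\mathbb FG$-modules with $H=H^*(C)\ne0$. Suppose that $\dim H^{\mathrm{even}}<p$ and $\dim H^{\mathrm{odd}}<p$. Put $S=\mathbb F[c_1,\dots,c_r]$. Then there is an $S$-linear endomorphism $a$ of $S\otimes H$ with $a^2=0$ such that:*

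1. *$a(H^q)\subseteq S\otimes(H^{q-1}\oplus H^{q-3}\oplus\cdots)$;*
2. *$(S\otimes H,a)$ is locally split exact away from the origin;*
3. *the homology of $(S\otimes H,a)$, localized at the origin, is nonzero.*

*Proof.* Let $U=\mathbb F[x]/(x^p)$. The derived endomorphism algebra of the $U$-module $\mathbb F$ has the minimal $A_\infty$-model
$$\mathcal E=\Lambda(\varepsilon)\otimes\mathbb F[u],\qquad|\varepsilon|=1,\quad|u|=2.$$
Its only nonzero operations are $m_2$ and $m_p$, and $m_p$ vanishes unless all its arguments have odd degree. This computation is due to Madsen; see [LPWZ]. The corresponding model for the $S\otimes U$-module $S$ is $S\otimes\mathcal E$.

Choose a basis $g_1,\dots,g_r$ of $G$, and let $x$ act on $S\otimes C$ as $\sum c_i(g_i-1)$. The $p$th power of this operator is zero.

Refine the Postnikov filtration of $C$ by composition series of the modules $H^q$. This exhibits $S\otimes C$ as an iterated extension of shifted trivial modules $S[-q]$. There is one for each vector in an ordered homogeneous basis of $H$, with lower degrees first.

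Such an iterated extension is represented by a twisted complex [K, §7]. That is, there is a strictly triangular matrix $\delta$ over $S\otimes\mathcal E$ such that $\operatorname{RHom}_{S\otimes U}(S,S\otimes C)$ is represented by
$$N=S\otimes H\otimes\mathcal E,\qquad dv=\sum_{j\ge1}\pm\, m_{j+1}(\delta,\dots,\delta,v).$$
The entry of $\delta$ from a basis vector of degree $q$ to an earlier one of degree $q'\le q$ has degree $q+1-q'$.

Write $\delta=\alpha+\varepsilon\beta$, where $\alpha$ and $\beta$ have entries in $S[u]$. Then $\alpha$ lowers the degree in $H$ by odd amounts, while $\beta$ preserves its parity.

A nonzero contribution of $m_p$ to $d$ requires a chain of $p-1$ nonzero entries of $\beta$. It therefore requires $p$ distinct basis vectors of the same parity. By hypothesis there are none, so $m_p$ does not contribute.

Thus $d$ is multiplication by $\delta$, with the usual signs. It follows that $\varepsilon N$ is a subcomplex, and that it is isomorphic to a shift of
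$$N/\varepsilon N=(S[u]\otimes H,\alpha).$$
The connecting homomorphism is induced, up to signs, by the strictly triangular matrix $\beta$. So it is nilpotent.

Let $a$ be $\alpha$ with $u$ set equal to $1$. Then $a^2=0$, and assertion 1 holds.

Now specialize at a point $c\in\overline{\mathbb F}^{\,r}$. The complexes involved are degreewise free over $S$, which has finite global dimension. So $N(c)$ computes the Ext groups from the trivial module to $C\otimes\overline{\mathbb F}$ over $\overline{\mathbb F}[x]/(x^p)$, with $x$ acting as $\sum c_i(g_i-1)$.

If $c\ne0$, then $\overline{\mathbb F}G$ is free over $\overline{\mathbb F}[x]/(x^p)$. Since $C$ is perfect, the Ext groups are bounded, and $N(c)[u^{-1}]$ is acyclic. The connecting homomorphism is then both bijective and nilpotent on the homology of $(\overline{\mathbb F}[u^{\pm1}]\otimes H,\alpha(c))$. So that homology is zero, and $a(c)$ is exact. Assertion 2 follows by Nakayama's lemma.

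If $c=0$, then $x$ acts as zero, and the Ext groups are $H\otimes\mathcal E\otimes\overline{\mathbb F}$. Comparing dimensions shows that $N(0)$ has zero differential, so $a(0)=0$. The first basis vector of $H$ is therefore a cycle which is not a boundary after localizing at the origin. This proves assertion 3. ∎

**Corollary 4.** *Under the hypotheses of Proposition 3, $H^q(C)\ne0$ for at least $r+1$ values of $q$.*

*Proof.* We use the Class Inequality of Avramov, Buchweitz and Iyengar [ABI]. Let $F$ be a differential module over a noetherian commutative algebra over a field. Suppose it has a filtration
$$0=F^{-1}\subseteq F^0\subseteq\dots\subseteq F^\ell=F$$
with finitely generated free quotients, and the differential maps $F^j$ into $F^{j-1}$. Then $\ell\ge\operatorname{height}\operatorname{Ann}H(F)$.

Filter $S\otimes H$ by the degree in $H$. By Proposition 3, the annihilator of its homology has height $r$. ∎

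## 7. Proof of Theorem B

Let $r=4$, and suppose that $b=\dim H^*(X)\le9$. The complex $C^*(X)$ is perfect, so its Euler characteristic is divisible by $p^4$ and must be zero. Hence
$$\dim H^{\mathrm{even}}(X)=\dim H^{\mathrm{odd}}(X)\le4.$$

**The case $p\ge5$.** Apply Proposition 3 and localize at the origin. We obtain a non-exact two-periodic complex $F^0\rightleftarrows F^1$ of free modules of rank at most $4$, over a regular local ring of dimension $4$. Here $F^0$ corresponds to even cohomology.

Let $V$ be the punctured spectrum of this ring. Line bundles on $V$ are trivial, $H^1(V,\mathcal O)=H^2(V,\mathcal O)=0$, and $H^0(V,\mathcal O)$ is the local ring itself. On $V$, the kernels $\mathcal K^i\subseteq F^i$ of the differential are vector bundles, with exact sequences
$$0\to\mathcal K^i\to F^i\to\mathcal K^{1-i}\to0\qquad(i=0,1).\tag{$10_i$}$$

A nonzero element of $H^0(X)$ gives a nowhere vanishing section of $\mathcal K^0$. If $\mathcal K^0$ has rank at most $2$, it is therefore built by extension from trivial line bundles, so it is free. Otherwise $\mathcal K^1$ has rank at most $1$ and is free. In either case, some $\mathcal K^i$ is free.

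Sequence $(10_i)$ now gives $H^1(V,\mathcal K^{1-i})=0$. So $(10_{1-i})$ splits. Then $\mathcal K^{1-i}$ is a summand of a free sheaf, hence free, and $(10_i)$ splits as well. Taking global sections shows that the periodic complex is exact. This is a contradiction.

**The case $p=3$.** It suffices to prove the VandeBogert–Walker inequality $b^{p-1}\ge p^r$, since $8^2<3^4$.

Replace $X$ by an equivalent finite-dimensional free $G$-simplicial set. Let $Y=X^p/G$, for the diagonal action, and let $\mathbb Z/p$ act on $Y$ by cyclic permutation of the factors. The fixed simplices are the classes of $(x,gx,\dots,g^{p-1}x)$ with $g\in G$. So the fixed set is a disjoint union of $p^r$ copies of $X/G$.

The first projection $Y\to X/G$ is a bundle with fibre $X^{p-1}$. Its monodromy on cohomology is unipotent, since it factors through $G$. Smith's inequality and the Serre spectral sequence give
$$p^r\dim H^*(X/G)\le\dim H^*(Y)\le b^{p-1}\dim H^*(X/G).$$
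The number $\dim H^*(X/G)$ is finite and nonzero, so we may cancel it. ∎

## 8. Proof of Theorem C

If $M$ has boundary, an effective action on $M$ extends to an effective action on its double. Also, every sufficiently large integer has a prime power factor at least $b^2$. So it suffices to prove the second assertion. We may assume $n\ge1$, and then $b\ge2$.

Write $q=p^e$, where now $p$ may equal $2$. Let $\Gamma=(\mathbb Z/q)^r$ act effectively on $M$, and let $E=p^{e-1}\Gamma\cong(\mathbb Z/p)^r$. Choose a maximal stabilizer $E'\le E$, and let $h$ be its rank. The fixed set $F=M^{E'}$ is nonempty, compact and $\Gamma$-invariant. The group $G=E/E'$, of rank $r-h$, acts freely on it.

We use sheaf cohomology and the following results of Smith theory [B].

- We have $\dim H^*(F)\le\dim H^*(M)\le b$.
- Components of fixed sets of $p$-groups are $\mathbb F$-cohomology manifolds.
- Borel's formula holds for actions on such cohomology manifolds. For $M$ it reads
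$$n-n(E')=\sum_{[E':J]=p}\big(n(J)-n(E')\big),$$
where $n(J)$ is the dimension of $M^J$ at a chosen point of $F$.

We first recall why
$$H^j(F)=0\quad\text{for }j>n-h.\tag{11}$$
Let $J_0$ be the intersection, inside $E'$, of the subgroups $J$ that contribute a nonzero term to Borel's formula. Applying the formula to $E'/J_0$ acting on $M^{J_0}$ gives $n(J_0)=n$. Since $M$ is connected, $J_0$ acts trivially on $M$, so $J_0=0$. There are therefore at least $h$ nonzero terms, and $n(E')\le n-h$. This holds at every point of $F$, which proves (11).

Let $C=R\Gamma(F;\mathbb F)$, regarded as a complex of $\mathbb FG$-modules. Its cohomology is nonzero and finite-dimensional. Moreover, $H^*_G(C)=H^*(F/G)$ is bounded, because $F/G$ is a compact metrizable space of dimension at most $n$. So $C$ is perfect.

We claim that $H^*(C)$ is nonzero in at least $r-h+1$ degrees.

If $p>b$, then $p$ is odd and the claim is Corollary 4.

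If $p\le b$, then $p^{e-1}\ge b$. Every $g\in\Gamma$ acts unipotently on $H^*(F)$, which has dimension at most $b$. Hence
$$g^{p^{e-1}}-1=(g-1)^{p^{e-1}}=0$$
on $H^*(F)$. Thus $E$, and so $G$, acts trivially on $H^*(C)$. The claim now follows from a theorem of Carlsson and Allday–Baumgartner–Puppe (see [ABIM]): for a non-acyclic perfect complex over an elementary abelian $p$-group of rank $d$, the Loewy lengths of the cohomology modules sum to at least $d+1$.

Combining the claim with (11) gives $r-h+1\le n-h+1$, that is, $r\le n$. ∎
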